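\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\FF}{\mathbb F}\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}\newcommand{\cS}{\mathcal S}\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}\newcommand{\cR}{\mathcal R}\newcommand{\cC}{\mathcal C}
\newcommand{\bI}{{\bf I}}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}
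\DeclareMathOperator{\EL}{EL}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\avg}{avg}

\begin{document}
\title{Uncomputability of sharp Bogomolov inequalities on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,H)$ be a polarized surface, and let $\delta_H(\nu)$ be the infimum of the discriminants of stable sheaves of total slope $\nu$. Coskun and Huizenga computed this function to arbitrary precision on Hirzebruch surfaces. In this paper, we prove that on general surfaces no algorithm computes $\delta_H(\nu)$ to within any fixed additive error. This holds already for simply connected, canonically polarized surfaces defined over $\QQ$.

It follows that every recursively enumerable list of valid Bogomolov inequalities is arbitrarily far from sharp, and that the central charges of geometric Bridgeland stability conditions cannot be enumerated. The proof realizes operator solutions of binary linear systems as stable bundles. Conversely, it extracts approximate solutions from the Hermite-Einstein connections of bundles of nearly the same discriminant, with estimates that do not depend on the rank.
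\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex projective surface with an ample divisor $H$. The first question about moduli spaces of sheaves on $X$ is which of them are nonempty. A sheaf of rank $r>0$ has \emph{total slope} and \emph{discriminant}
$$\nu=\frac{c_1}{r},\qquad \Delta=\frac12\nu^2-\frac{\ch_2}{r}.$$
Stable sheaves have $\Delta\ge0$ by Bogomolov's theorem, and they exist when $\Delta\gg0$ (see \cite{HL}). The boundary between these two regimes is the \emph{sharp Bogomolov function}
$$\delta_H(\nu)=\inf\{\Delta(\cV):\cV\textrm{ is $\mu_H$-stable of total slope }\nu\}.$$

Dr\'ezet and Le Potier \cite{DLP} determined this boundary on $\PP^2$, and Rudakov \cite{Rudakov} did so on the anticanonically polarized quadric. On K3 and abelian surfaces it is governed by the Mukai lattice \cite{Yoshioka}. For Hirzebruch surfaces with an arbitrary polarization, Coskun and Huizenga \cite{CH} showed that exceptional bundles no longer suffice, and gave an algorithm that approximates the boundary to any precision. Much less is known on surfaces of general type; see \cite{SchmidtSung} for rank two, and \cite{Dell,FLZ} for surfaces with finite Albanese morphism and their free quotients.

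The natural goal of this line of work is a procedure that produces the sharp Bogomolov inequality of any given surface, at least approximately. In this paper, we show that there is no such procedure.

\subsection{Sharp Bogomolov inequalities}
When a surface is the input of an algorithm, it is given by equations over $\QQ$, and a total slope is given by a $\QQ$-divisor.

\begin{theorem}\label{thm-main}
Fix $C>0$. There is no algorithm which, given a simply connected smooth projective surface $X$ over $\QQ$ with $K_X$ ample and a total slope $\nu$, returns a rational number within $C$ of $\delta_{K_X}(\nu)$.
\end{theorem}

Theorem \ref{thm-main} comes from the following reduction of the halting problem.

\begin{theorem}[See Theorem \ref{thm-reduction}]\label{thm-gap}
There is an algorithm which, given a Turing machine $M$, lists triples $(X_j,\nu_j,\Delta_j)$, $j\ge1$, with $X_j$ as in Theorem \ref{thm-main} and $\Delta_j\in\QQ$, with the following properties.
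\begin{enumerate}
\item If $M$ halts, then for every $j$ there is a $\mu_{K_{X_j}}$-stable bundle of total slope $\nu_j$ and discriminant $\Delta_j$.
\item If $M$ does not halt, then for every $C$ there is a $j$ such that all $\mu_{K_{X_j}}$-semistable sheaves of total slope $\nu_j$, of any rank, have $\Delta>\Delta_j+C$.
\end{enumerate}
\end{theorem}

Thus Theorem \ref{thm-main} is unchanged if $\delta_H$ is defined using slope semistability or Gieseker (semi)stability. It is also unchanged if the infimum is restricted to $\Delta\ge\frac12$ as in \cite{CH}, since by elementary modifications this changes $\delta_H$ by at most $\frac32$.

An upper bound for $\delta_H(\nu)$ is witnessed by a single bundle. The obstruction lies in the lower bounds.

\begin{corollary}\label{cor-list}
Let $\mathcal B$ be a recursively enumerable set of triples $(X,\nu,c)$, each satisfying $\delta_{K_X}(\nu)\ge c$. For every $C>0$ there is a pair $(X,\nu)$ as in Theorem \ref{thm-main} such that $c\le\delta_{K_X}(\nu)-C$ whenever $(X,\nu,c)\in\mathcal B$.
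\end{corollary}

For example, $\mathcal B$ can be the set of all strong Bogomolov inequalities that are provable in a given sound, recursively axiomatized theory.

\subsection{Bridgeland stability}
For a divisor class $B$ and $a\in\RR$, put
$$Z_{B,a}=-\ch_2^B+a\ch_0+iH\cdot\ch_1^B,\qquad \ch^B=e^{-B}\ch.$$
The \emph{Le Potier function} of \cite{Dell,FLZ} determines when $Z_{B,a}$ is the central charge of a \emph{geometric} stability condition, meaning one for which skyscraper sheaves are stable of phase $1$. Our lower bounds apply to this function as well.

\begin{corollary}\label{cor-Bridgeland}
Consider triples $(X,B,a)$ with $X$ as in Theorem \ref{thm-main}, $H=K_X$, and $B,a$ rational. The set of triples for which $Z_{B,a}$ is the central charge of a geometric stability condition is not recursively enumerable.
\end{corollary}

\subsection{Configurations of subspaces}
Our source of undecidability is the theorem $\textrm{LIN-MIP}^*=\textrm{RE}$, proved in recent preprints of Fu, Yu, Zhang and Zhao \cite{FYZZ} and of Xu \cite{Xu}. It strengthens $\textrm{MIP}^*=\textrm{RE}$ \cite{JNVWY}, and we use it as a black box (Theorem \ref{thm-LIN}). We first convert it to a statement about stable configurations of subspaces (Theorem \ref{thm-config}).

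Such configurations have been used to build bundles since the work of Klyachko \cite{Klyachko}, and Payne \cite{Payne} used them to prove Murphy's law for toric bundles. K\"uhne and Yashfe \cite{KY1,KY2} showed that it is undecidable whether a matroid is realized by subspace arrangements, exactly or in the limit. Two further difficulties arise here. First, undecidability of an exact or limiting existence question is compatible with computability to any precision. Second, moduli spaces of semistable objects are proper, so we cannot simply require subspaces to be transverse, and degenerate configurations have to be excluded by stability.

We exclude them by a nonlinear form of \.Zuk's spectral argument \cite{Zuk}. The closest earlier result is due to Bachner \cite{Bachner}, who proved such an inequality for invertible matrices and applied it to the groups $\EL_3$ to construct groups that are not linear sofic. Lemma \ref{lem-triangle} is a version for arbitrary linear relations.

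\subsection{Root stacks}
Next we encode a configuration by curves $D_i$ on a blowup $S$ of $\PP^2$, and pass to the stack $\cS_N$ of $N$th roots of the $D_i$. A stable configuration gives a stable bundle on $\cS_N$ whose discriminant has order $N^{-2}$.

The main geometric step is a converse (Proposition \ref{prop-residue}). \emph{Any} stable bundle with invariants of this size has a nearly flat Hermite-Einstein connection, and the residues of the connection along the $D_i$ control its discriminant. As in Gromov's work on K-area \cite{Gromov}, simple connectivity trivializes a nearly flat bundle with bounds that are uniform in the rank. Here the curvature is only controlled in $L^2$.

\subsection{Cyclic covers}
Finally, we replace the stack by a surface. We prove that lower bounds on discriminants pass, with arbitrarily small loss and in all ranks at once, to cyclic covers with sufficiently positive branch curve (Theorem \ref{thm-cover}). This applies to every surface and may be useful elsewhere.

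\begin{remark}
The surface in Theorem \ref{thm-main} is part of the input, and its Picard rank is unbounded. We do not construct a single surface on which $\delta_H$ is an uncomputable function.
\end{remark}

\subsection*{Organization of the paper}
In \S\ref{sec-prelim}, we fix notation and state the results we quote. In \S\ref{sec-config}, we attach configurations of subspaces to a Turing machine. In \S\ref{sec-root}, we compare them with stable bundles on root stacks. In \S\ref{sec-cover}, we study cyclic covers. In \S\ref{sec-proof}, we prove the results stated above.

\section{Preliminaries}\label{sec-prelim}

In this section, we collect what we need about stability, matrices and linear systems.

\subsection{Orbifold surfaces}
An \emph{orbifold surface} is a smooth, connected, two-dimensional Deligne-Mumford stack over $\CC$ with trivial generic stabilizer and projective coarse space. Slope stability and the Harder-Narasimhan and Jordan-H\"older filtrations are defined as in \cite{HL}. All sheaves whose stability we discuss are torsion-free.

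A $\mu_H$-stable bundle on an orbifold surface has a Hermite-Einstein metric for every orbifold K\"ahler form in the class $H$ (\cite[Theorem 4.2]{ES}, \cite[Theorem 1]{Faulk}). In particular, $\mu_H$-semistable sheaves satisfy $\Delta\ge0$.

\subsection{The Le Potier function}\label{ssec-LP}
Let $\cS$ be an orbifold surface, let $B$ be a real divisor class, and rescale the polarization so that $H^2=1$. By the Hodge index theorem, $|\xi|_H^2=2(\xi\cdot H)^2-\xi^2$ is a positive definite form on divisor classes. For a sheaf $\cV$, put
$$x(\cV)=(\nu-B)\cdot H,\qquad E(\cV)=\frac{x^2}{2}-\frac{\ch_2^B}{r}=\Delta+\frac{x^2-(\nu-B)^2}{2}.$$
Then $E(\cV)\ge0$ if $\cV$ is $\mu_H$-semistable. Twisting by a line bundle proportional to $H$ does not change $E$. Define
$$\lambda(\cS,H,B)=\sup_{\eta>0}\ \inf\{E(\cV):\cV\textrm{ is $\mu_H$-semistable and }|x(\cV)|\le\eta\}.$$
By passing to a Jordan-H\"older factor and taking its double dual, we may restrict the infimum to $\mu_H$-stable bundles.

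Up to normalization, $-\lambda$ is the Le Potier function. On a surface $X$, Dell's theorem \cite[\S5]{Dell} says that $Z_{B,a}$ is the central charge of a geometric stability condition if and only if $a>-\lambda(X,H,B)$.

We allow the intersection form and $\ch_2$ to be multiplied by a common positive constant. This multiplies $\lambda$ by the same constant.

Given a sequence of triples $(\cS_k,H_k,B_k)$, a \emph{$\gamma$-sequence} is a sequence of $\mu_{H_k}$-semistable sheaves with $x\to0$ and $\limsup E\le\gamma$. We write $\avg$ for averages, which for families of sheaves are weighted by rank.

\begin{lemma}\label{lem-select}
\begin{enumerate}
\item If there are finite families of $\mu_{H_k}$-semistable sheaves with $\avg|x|\to0$ and $\limsup\avg E\le\gamma$, then there is a $\gamma$-sequence.
\item Let $H_k'$ be ample with $(H_k')^2=1$ and $H_k\cdot H_k'\to1$. If there is a $\gamma$-sequence for the $H_k$, then there is one for the $H_k'$.
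\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\avg|x|\le\epsilon^2$, then the members with $|x|\le\epsilon$ have total weight at least $1-\epsilon$. Since $E\ge0$, one of them has $E\le(1-\epsilon)^{-1}\avg E$.

(2) This is a change of polarization argument as in \cite{Langer}. Drop the index $k$, let $\cV$ be the given sheaf, and put $c=-\ch_2^B(\cV)/r\le E(\cV)$. Let $B+\xi_j$ be the total slopes of its $\mu_{H'}$-Harder-Narasimhan factors. Put $b_j=\xi_j\cdot H'$ and $\sigma=\avg b_j^2$. Bogomolov's inequality for the factors gives $\avg|\xi_j|_{H'}^2\le2c+2\sigma$.

The $b_j$ decrease and $\cV$ is $\mu_H$-semistable, so summation by parts gives $\avg b_j(\xi_j\cdot H-x(\cV))\le0$. With $\theta=|H'-H|_{H'}$, we get
$$\sigma=\avg b_j\,\xi_j\cdot H+\avg b_j\,\xi_j\cdot(H'-H)\le\sqrt\sigma\left(|x(\cV)|+\theta\sqrt{2c+2\sigma}\right).$$
Since $\theta\to0$, this forces $\sigma\to0$. The factors have $\avg E=c+\sigma/2$ with respect to $H'$, and (1) applies.
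\end{proof}

\subsection{Matrices}
For an $r\times r$ matrix, let $\tr=\frac1r\Tr$, $\|A\|_1=\tr|A|$ and $\|A\|_2^2=\tr A^*A$. Then $\|A\|_1\le\|A\|_2$ and $\|AA'\|_1\le\|A\|_2\|A'\|_2$. If $A$ and $Q$ are Hermitian and $Q$ has integer eigenvalues, then Lidskii's inequality gives $\tr\dist(A,\ZZ)\le\|A-Q\|_1$.

A \emph{matrix ultraproduct} is the algebra of sequences of matrices with bounded operator norm, modulo the sequences with $\|\cdot\|_2\to0$ along a nonprincipal ultrafilter. It is a von Neumann algebra with a faithful trace. Its projections and unitaries are represented by sequences of projections and unitaries.

\subsection{Binary linear systems}
To a system of linear equations over $\FF_2$ we associate the following relations in noncommuting variables. Each variable $s$ satisfies $s^2=1$. Two variables in a common equation satisfy $(ss')^2=1$. An equation $s_1+\cdots+s_l=b$ gives $s_1\cdots s_l=(-1)^b$. Thus every relation has the form $w=\epsilon_w$, where $w$ is a word and $\epsilon_w=\pm1$.

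\begin{theorem}[{\cite[Theorem 1]{FYZZ}; see also \cite[Theorem 1.1]{Xu}}]\label{thm-LIN}
There is an algorithm which assigns a binary linear system to a Turing machine $M$ so that the following hold.
\begin{enumerate}
\item If $M$ halts, then the relations have a solution in unitary matrices.
\item If $M$ does not halt, then there is no sequence of tuples of unitary matrices with $\|w-\epsilon_w\|_2\to0$ for all relations.
\end{enumerate}
\end{theorem}

The cited papers state (2) by saying that the associated game has entangled value less than $1$. A sequence as in (2) would make this value equal to $1$ \cite{SV}.

In case (1), the solution and $-1$ generate a linear group, which is residually finite by Malcev's theorem. Take a finite quotient $G$ in which the image $J$ of $-1$ is nontrivial. For every odd prime $p$, we obtain a nonzero finite algebra $\Lambda=\FF_p[G]/(J+1)$ which is generated by a solution of the relations.

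\section{Stable configurations of subspaces}\label{sec-config}

In this section, we translate Theorem \ref{thm-LIN} into a problem about subspaces in which the only conditions are inclusions and stability.

\begin{definition}
A \emph{weighted incidence structure} $\bI$ consists of a finite set $I$ divided into \emph{points} and \emph{lines}, a relation $i\prec j$ between points $i$ and lines $j$, and positive rational numbers $h_i,\alpha_i$ for $i\in I$ with $\sum h_i\alpha_i=1$.
\begin{enumerate}
\item A \emph{stable realization} is a finite-dimensional complex vector space $V\ne0$ with subspaces $W_i$ of dimension $\alpha_i\dim V$, such that $W_i\subset W_j$ for $i\prec j$ and
$$\sum h_i\dim(U\cap W_i)<\dim U\qquad\textrm{for all subspaces }0\ne U\subsetneq V.$$
\item An \emph{approximate realization} is a sequence of tuples $(P_i)$ of orthogonal projections in matrix algebras such that
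$$\tr P_i\to\alpha_i,\qquad \tr P_i(1-P_j)\to0\ \textrm{ for } i\prec j,\qquad \Big\|\sum h_iP_i-1\Big\|_2\to0.$$
\end{enumerate}
\end{definition}

Exact solutions of the equations in (2) are known as orthoscalar representations of posets \cite{FSY}.

\begin{theorem}\label{thm-config}
There is an algorithm which, given a Turing machine $M$, produces an integer $m_0$ and weighted incidence structures $\bI_m$ for $m>m_0$ with the following properties. If $M$ halts, then every $\bI_m$ has a stable realization. Otherwise, $\bI_m$ has no approximate realization for $m\gg0$.
\end{theorem}

\subsection{A complex with expanding links}
Fix a prime $p>107^2$. Let $\Gamma_0$ be the free product of copies of $\ZZ/2$ generated by the variables of the linear system of $M$. We write $\EL_n$ for the group generated by elementary matrices. A \emph{corner} of a triangle is the pair of its edges at one of its vertices. The next construction is the coset complex of Kaufman and Oppenheim \cite{KO}, and the estimate goes back to Ershov and Jaikin-Zapirain \cite{EJ}.

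\begin{proposition}\label{prop-complex}
One can construct a finite connected complex $\cK$, which is a union of triangles each having three distinct vertices, and a surjection
$$\phi:\pi_1(\cK,v_0)\to\EL_6(\FF_p[\Gamma_0])$$
with the following property. If $f$ is a function from the edges at a vertex $v$ to a real Hilbert space and $\sum f(e)=0$, then
\begin{equation}\label{eq-link}
\sum\langle f(e),f(e')\rangle\le\frac1{2\sqrt p}\sum\left(\|f(e)\|^2+\|f(e')\|^2\right),
\end{equation}
where the sums run over the corners $(e,e')$ at $v$.
\end{proposition}

\begin{proof}
Let $\cR$ be the ring of $2\times2$ matrices over $\FF_p[\Gamma_0]$, so that $\EL_3(\cR)=\EL_6(\FF_p[\Gamma_0])$. Let $\cR_1\subset\cR$ be a finite-dimensional subspace which contains $1$ and generates $\cR$. Let $G_1,G_2,G_3$ be the groups of elementary matrices with entries from $\cR_1$ in the positions $(1,2)$, $(2,3)$, $(3,1)$. Taking commutators shows that they generate $\EL_3(\cR)$. Each $G_{ij}=\langle G_i,G_j\rangle$ is a finite $p$-group of nilpotency class $2$, and it has a retraction onto $G_i$ which kills $G_j$.

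Embed $G_i$ in $G_{12}\times G_{23}\times G_{31}$ diagonally, using the two factors that contain it. The images generate a finite $p$-group $\Pi$. Because of the retractions, the images of $G_i$ and $G_j$ generate a copy of $G_{ij}$. Now embed each $G_i$ diagonally in $\Gamma=\EL_3(\cR)\times\Pi$. These subgroups generate $\Gamma$, since $\EL_3(\cR)$ is perfect and $\Pi$ is solvable.

Consider the connected complex whose triangles, edges and vertices are the elements $g\in\Gamma$, the cosets $gG_i$ and the cosets $gG_{ij}$. The normal subgroup $\EL_3(\cR)\times1$ meets each $G_{ij}$ trivially, so it acts freely. The quotient is $\cK$, and the covering gives $\phi$.

The corners at a vertex of type $12$ are indexed by $G_{12}$, and the edges by the cosets of $G_1$ and $G_2$. Thus $f$ is a pair of functions $f_1,f_2$ on $G_{12}$, where $f_i$ is right $G_i$-invariant. Their means are opposite, so the constant parts contribute nonpositively to $\langle f_1,f_2\rangle$. It suffices to show that in each nontrivial irreducible representation of $G_{12}$, the product of the projections onto the $G_1$- and $G_2$-invariants has norm at most $p^{-1/2}$.

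For a one-dimensional representation the product is zero. Otherwise there are $g_i\in G_i$ whose commutator acts by a primitive $p$th root of unity. Then $g_2$ permutes the eigenspaces of $g_1$ cyclically, so the projections $Q_i=\frac1p\sum_{j=0}^{p-1} g_i^j$ satisfy $Q_1Q_2Q_1=Q_1/p$. The $G_i$-invariants lie in the image of $Q_i$, and the bound follows.
\end{proof}

For each variable $s$, the scalar matrix $s\cdot1$ lies in $\EL_6(\FF_p[\Gamma_0])$ by Whitehead's lemma, since $s=s^{-1}$. By searching, we find an edge loop $\gamma_s$ with $\phi(\gamma_s)=s\cdot1$. For a word $w$, let $\gamma_w$ be the corresponding concatenation of these loops.

\subsection{The incidence structure}
We build a complex $\cK^\pm$ whose triangles carry signs. Its vertices are those of $\cK$ and a new vertex $z$. Its \emph{principal} edges are two copies $e^+,e^-$ of each edge $e$ of $\cK$, and an edge $f_0$ from $z$ to $v_0$. Each triangle of $\cK$ has eight lifts, and the sign of a lift is the product of the signs of its edges.

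For each relation $w=\epsilon_w$, we also add a cone. Suppose $\gamma_w$ has edges $e_1,\dots,e_l$ and vertices $v_0,\dots,v_l=v_0$. Add new edges $f_j$ from $z$ to $v_j$ for $0<j<l$, and put $f_l=f_0$. Add triangles $(f_{j-1},e_j^+,f_j)$, with sign $+1$ for $j<l$ and sign $\epsilon_w$ for $j=l$.

Suppose we are given Hermitian spaces $V_v$ of the same dimension at the vertices, and unitary maps along the edges, such that the holonomy around each triangle equals its sign. Then $V=\bigoplus V_v$ contains the following subspaces. This table defines $I$ and $\prec$.
\begin{center}\medskip
\begin{tabular}{llll}
 & index & subspace & incident points\\\hline
point & vertex $v$ & $V_v$ & \\
point & edge $e$ & the graph $W_e$ & \\
point & positive triangle $t$ & parallel sections over $t$ & \\
line & $\bar e$, for $e$ joining $u,v$ & $V_u\oplus V_v$ & $u,v,e$\\
line & negative triangle $t$ & $\sum_{e\subset t}W_e$ & the edges of $t$\\
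line & $(t,e)$, $t$ positive, $e\subset t$ & $W_e\oplus V_v$, $v$ opposite $e$ & $t,e,v$
\end{tabular}\medskip
\end{center}
Points have the dimension of $V_v$, and lines have twice this dimension. For a negative triangle, this is because the holonomy $-1$ makes the three graphs dependent. Accordingly, if $\cK^\pm$ has $n_0$ vertices, put $\alpha_i=1/n_0$ for points and $\alpha_i=2/n_0$ for lines.

Let $I^*\subset I$ be the complement of the set of vertices. For $i\in I^*$, the diagonal block at $v$ of the orthogonal projection onto $W_i$ is a scalar $c_{iv}\in\{0,\frac13,\frac12,\frac23,1\}$ which depends only on $i$ and $v$. For $m>m_0:=|I|$, put $k_i=1$ for principal edges, $k_i=1/m$ for the other $i\in I^*$, and
$$k_v=m-\sum_{i\in I^*}k_ic_{iv}>0$$
for vertices. The weights of $\bI_m$ are $h_i=k_i/m$. We have $\sum h_i\alpha_i=1$, since $\sum_vc_{iv}=n_0\alpha_i$.

\begin{proof}[Proof of Theorem \ref{thm-config} when $M$ halts]
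The group $\pi_1(\cK)$ surjects onto the finite group $\EL_6(\Lambda)$, and $\gamma_w$ maps to $\epsilon_w$. Choose an irreducible unitary representation of $\EL_6(\Lambda)$ on which the central element $-1$ acts by $-1$. It gives an irreducible local system on $\cK$, with transport maps $g_e$. Put $\pm g_e$ on $e^\pm$, put the identity on $f_0$, and extend over the cones by parallel transport. This gives subspaces $W_i\subset V$ as in the table.

If $U=\bigoplus U_v$ is a graded subspace, then for $i\in I^*$ we have
$$\dim(U\cap W_i)\le\Tr(P_UP_{W_i})=\sum_vc_{iv}\dim U_v,$$
with equality only if the two projections commute. Hence $\sum_{i\in I} k_i\dim(U\cap W_i)\le m\dim U$. If equality holds, then the $U_v$ form a local subsystem, so $U$ is $0$ or $V$.

If $U$ is not graded, compare it with $U_0=\bigoplus(U\cap V_v)$. Passing from $U_0$ to $U$ increases the left side by at most $|I|\dim(U/U_0)$, and it increases the right side by $m\dim(U/U_0)$. So the inequality is again strict.
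\end{proof}

\subsection{Approximate realizations}
Suppose now that $\bI_m$ has an approximate realization for infinitely many $m$. For each such $m$, choose projections $P_i$ for which all errors are at most $m^{-3}$. Put $Y=\sum_{i\in I^*}k_i(P_i-\sum_vc_{iv}P_v)$. Its operator norm is bounded independently of $m$, and
$$\Big\|m\Big(\sum_vP_v-1\Big)+Y\Big\|_2\le m^{-2}.$$
Thus $\|\sum P_v-1\|_2=O(1/m)$, and expanding the square gives $\sum_{u\ne v}\tr P_uP_v=O(m^{-2})$. Multiplying the displayed operator by $P_v$ on both sides then gives $\|P_vYP_v\|_1=O(1/m)$.

Pass to the ultraproduct as $m\to\infty$. For the rest of this section, rescale the trace so that $\tr P_v=1$, and write $\|\cdot\|$ for the associated $2$-norm. The $P_v$ are now mutually orthogonal, and $P_i\le P_j$ whenever $i\prec j$. Comparing traces gives the following facts.
\begin{itemize}
\item If $e$ joins $u$ and $v$, then $P_e\le P_{\bar e}=P_u+P_v$. Write $P_e^c=P_u+P_v-P_e$.
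\item For a negative triangle, the three $P_e$ lie under a projection of trace $2$.
\item For a positive triangle $t$, the three $P_e^c$ lie under a projection of trace $2$. Indeed, $P_t\le P_{(t,e)}=P_e+P_v$, so each $P_e^c$ lies under $\sum_{v\in t}P_v-P_t$.
\end{itemize}
For an edge $e$ at $v$, consider the self-adjoint contraction
$$T_{v,e}=2P_vP_eP_v-P_v.$$
Replacing $P_e$ by $P_e^c$ changes its sign, and $\tr T_{u,e}+\tr T_{v,e}=0$. If $T_{u,e}=0$, then $P_e^2=P_e$ shows that $2P_vP_eP_u$ is an isometry from $P_u$ to $P_v$. It is unitary because the traces are equal. Hence $P_e$ is its graph, and $T_{v,e}=0$.

The equation $P_vYP_v=0$ says that the sum of the $T_{v,e}$ over the principal edges at $v$ is zero. At $z$, this shows that $P_{f_0}$ is the graph of a unitary. Therefore, at every vertex $v$ of $\cK$,
\begin{equation}\label{eq-harmonic}
\sum_{e\ni v}(T_{v,e^+}+T_{v,e^-})=0.
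\end{equation}

A corner of a triangle $t$ of $\cK^\pm$ gives two operators $a=T_{v,e}$ and $c=T_{v,e'}$. Summing over the three corners, put
$$\eta(t)=\sum\tr(ac),\qquad\sigma(t)=\sum(\|a\|^2+\|c\|^2).$$

\begin{lemma}\label{lem-triangle}
Averaging over the eight lifts of a triangle of $\cK$, we have $\avg\sigma\le214\avg\eta$.
\end{lemma}

\begin{proof}
Let $t$ be a negative lift, with edge projections $P,P',P''\le Q$ and $\tr Q=2$. Let $a,c$ be the operators at the corner of $P$ and $P'$, and write $1$ for $P_v$ when computing with them. Then $\tr PP'=\frac14\tr(1+a)(1+c)$, and similarly at the other corners. Hence
$$\Big\|P+P'+P''-\frac32Q\Big\|^2=2\tr(PP'+P'P''+P''P)-\frac32=\frac{\eta(t)}2.$$
Put $Z=P+P'-Q$ and $Z_0=\frac12Q-P''$. They have operator norms at most $1$ and $\frac12$, and $\|Z-Z_0\|^2=\eta(t)/2$. We also have $PZ^2P=PP'P$ and $PZ_0^2P=P/4$. Therefore $\|PP'P-P/4\|^2\le\frac98\eta(t)$. In terms of $a$ and $c$, this reads
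$$\tr\big((a+c+ac)^2\big)\le18\eta(t).$$
For a positive lift, the same argument with complements gives this inequality with $a,c$ replaced by $-a,-c$.

Changing the sign of the edge opposite the corner turns $t$ into a positive lift $t'$ with the same $a$ and $c$. Adding the two inequalities gives
\begin{equation}\label{eq-two}
\|a+c\|^2+\tr(acac)\le9(\eta(t)+\eta(t')).
\end{equation}
Write $a=s+d$ and $c=s-d$, so that $s^2+d^2\le1$. Then
$$\tr(acac)=\|s^2-d^2\|^2-\|[d,s]\|^2\ge\tr(s^4+d^4-6s^2d^2).$$
Since $\tr s^2\ge\tr(s^4+s^2d^2)$, we get $\tr(acac)+3\tr s^2\ge\tr(4s^4-3s^2d^2+d^4)\ge0$. Thus $\tr(acac)\ge-\frac34\|a+c\|^2$, and \eqref{eq-two} gives $\|a+c\|^2\le36(\eta(t)+\eta(t'))$. Averaging over the lifts and summing over the corners, we obtain $\avg\sigma+2\avg\eta\le216\avg\eta$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm-config}]
By \eqref{eq-harmonic}, we may apply \eqref{eq-link} at each vertex to $f(e)=\frac12(T_{v,e^+}+T_{v,e^-})$. Summing over the triangles of $\cK$ gives
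$$\sum\avg\sigma\le214\sum\avg\eta\le\frac{107}{\sqrt p}\sum\avg\sigma.$$
Since $p>107^2$, every $T_{v,e^\pm}$ vanishes. So every principal edge is the graph of a unitary.

Suppose two edges of a triangle are graphs of unitaries, and use them to identify the three vertices. If the triangle is negative, its projection of trace $2$ is the span of $(1,1,0)$ and $(0,1,1)$, so the third edge is $(1,0,-1)$. If it is positive, taking complements shows that the third edge is $(1,0,1)$. In both cases the third edge is the graph of a unitary, and the holonomy is the sign of the triangle.

Applying this around each cone, we find that the holonomy along $\gamma_w$, computed with the edges $e^+$, is $\epsilon_w$. The holonomies along the $\gamma_s$ therefore solve the relations in the corner of the ultraproduct cut out by $P_{v_0}$. Lifting them to unitary matrices, we conclude from Theorem \ref{thm-LIN} that $M$ halts.
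\end{proof}

\section{Stable bundles on root stacks}\label{sec-root}

Throughout this section, we fix a weighted incidence structure $\bI$ and put $n=|I|$. We show that a sharp Bogomolov inequality on a root stack distinguishes the two cases of Theorem \ref{thm-config}.

\subsection{The surface and its root stacks}
Choose $n$ lines in $\PP^2$ over $\QQ$, indexed by $I$, with no three concurrent. Blow up the intersection point of each pair whose indices are not incident. Then blow up further rational points, each lying on just one line, until every strict transform $D_i$ has $D_i^2=-2n-2$. Call the resulting surface $S$, and put $D=\sum D_i$. Two curves $D_i,D_j$ meet exactly when their indices are incident, and the matrix $(D_i\cdot D_j)$ is negative definite.

The complement $S\setminus D$ is simply connected. Indeed, its fundamental group is normally generated by the meridians of the $D_i$. Each meridian bounds a disc in an exceptional curve that meets $D$ only once.

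There is an ample class $H$, proportional to an integral one, with
$$H^2=1,\qquad H\cdot D_i=\kappa h_i\quad\textrm{for some }\kappa>0.$$
To construct it, start with an ample divisor $H'$ and a rational $\epsilon>0$ with $\epsilon h_i<H'\cdot D_i$ for all $i$. Solve $(H'+\sum y_jD_j)\cdot D_i=\epsilon h_i$. Negative definiteness gives $y_j>0$, so $H'+\sum y_jD_j$ is ample by the Nakai-Moishezon criterion. Now rescale.

Let $\cS_N\to S$ be the orbifold surface obtained by taking an $N$th root of each $D_i$. It carries divisors $R_i$ with $NR_i=D_i$. For a tuple $A=(A_i)$ of Hermitian matrices, put
$$q(A)=-\frac12\sum_{i,j}(D_i\cdot D_j)\tr A_iA_j=(n+1)\sum_i\tr A_i^2-\sum_{i\prec j}\tr A_iA_j.$$
Note that $q(A)\ge\sum\tr A_i^2$. Finally, put
$$\nu_0=\sum\alpha_iD_i,\qquad q_0=(n+1)\sum_i\alpha_i-\sum_{i\prec j}\alpha_i,\qquad\Delta_0=\frac12\nu_0^2+q_0.$$

\begin{theorem}\label{thm-root}
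\begin{enumerate}
\item If $\bI$ has a stable realization, then for every $N\ge n$ there is a $\mu_H$-stable bundle on $\cS_N$ of total slope $\nu_0/N$ and discriminant $\Delta_0/N^2$.
\item If $\bI$ has no approximate realization, then there is a rational class $\beta$ with $\beta\cdot H=\nu_0\cdot H$ such that for $N\gg0$
$$N^2\lambda(\cS_N,H,\beta/N)>\Delta_0-\tfrac12(\nu_0-\beta)^2.$$
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of (1)]
Let $\cV\subset V\otimes\OO(\sum R_i)$ be the sheaf of sections whose polar part along each $R_i$ lies in $W_i$. It is locally free, because locally we can choose a basis of $V$ adapted to the relevant subspaces. The quotient $\cV/(V\otimes\OO)$ has a filtration whose factors are $W_i\otimes\OO_{R_i}(R_i)$ for $i\in I$ and $W_i\otimes\OO_{R_i\cap R_j}(R_i+R_j)$ for $i\prec j$. Hence $\nu(\cV)=\nu_0/N$ and $\ch_2(\cV)/r=-q_0/N^2$.

Let $\cU\subset\cV$ be saturated of rank $s$, with $0<s<r$. Let
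$$\cU_0\subset V\otimes\OO_S,\qquad\cU_i\subset V\otimes\OO_S+W_i\otimes\OO_S(D_i)$$
be the saturated subsheaves on $S$ with the same generic fiber as $\cU$. Suppose the fiber of $\cU_0$ meets $W_i$ in dimension $l_i$ at a general point of $D_i$, and in dimension $s_i$ at a general point of $S$. Then $c_1(\cU)=c_1(\cU_0)+\sum l_iR_i$ and $c_1(\cU_i)=c_1(\cU_0)+l_iD_i$.

The sheaf $\cU_i$ has a subsheaf of rank $s_i$ contained in $W_i\otimes\OO_S(D_i)$, and the quotient embeds in a trivial bundle. So $\deg\cU_i\le s_i\kappa h_i$. Since $\deg\cU_0\le0$, stability of the realization gives
$$\deg\cU=\Big(1-\frac nN\Big)\deg\cU_0+\frac1N\sum\deg\cU_i\le\frac\kappa N\sum h_is_i<\frac{\kappa s}N=s\mu_H(\cV).\qedhere$$
\end{proof}

\subsection{Almost parallel frames}
Pointwise norms of matrix-valued forms are taken with respect to $\|\cdot\|_2$ unless we say otherwise. This normalization makes the following constant independent of the rank.

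\begin{lemma}\label{lem-frame}
Let $\Omega$ be a compact subset of a simply connected Riemannian manifold. There are a compact set $\Omega'\supset\Omega$ and a constant $C$ with the following property. Let $\cV$ be a Hermitian bundle of any rank $r$, with a unitary connection $\nabla$ of curvature $F$. Then near $\Omega$ there is a smooth bundle map $u:\CC^r\to\cV$ of operator norm at most $1$ with
$$\|\nabla u\|_{L^2(\Omega)}+\|\dist(u)\|_{L^2(\Omega)}\le C\|F\|_{L^2(\Omega')},$$
where $\dist(u)$ is the pointwise distance from $u$ to the unitary frames.
\end{lemma}

\begin{proof}
Take a locally finite cover by geodesically convex balls $U_j$, each inside a relatively compact coordinate ball. Its nerve is simply connected. Choose a finite subfamily that covers $\Omega$ and has connected nerve. Then choose a larger finite subfamily in whose nerve all loops of the first nerve are contractible. Let $\Omega'$ contain the coordinate balls of the larger family, and put $\epsilon=\|F\|_{L^2(\Omega')}$.

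On a coordinate ball, the radial gauge centered at $x$ has connection form bounded at $y$ by $C\int_0^1|F(x+t(y-x))|\,dt$. Square this and integrate over $x$ and $y$, noting that one of $t$ and $1-t$ is at least $\frac12$. For a suitable $x$, we get a unitary frame $u_j$ on $U_j$ with $\|\nabla u_j\|_{L^2}\le C\epsilon$.

The Poincar\'e inequality holds with the same constant for functions with values in any Hilbert space. So on each overlap, $u_j^*u_k$ is within $C\epsilon$ in $L^2$ of a constant unitary matrix $c_{jk}$. On triple overlaps we get $\|c_{jk}c_{kl}c_{lj}-1\|_2\le C\epsilon$.

Multiply the frames by constant unitaries so that $c_{jk}=1$ on a spanning tree of the first nerve. Every other edge of this nerve closes a loop, and the loop is contracted by a bounded number of triangles. Hence $\|c_{jk}-1\|_2\le C\epsilon$ and $\|u_j-u_k\|_{L^2}\le C\epsilon$ on all overlaps of the first family. Take $u=\sum\psi_ju_j$ for a partition of unity $\psi_j$. The estimates follow, since on $U_k$ we have $\nabla u=\sum\psi_j\nabla u_j+\sum d\psi_j\,(u_j-u_k)$.
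\end{proof}

\subsection{Residues of Hermite-Einstein connections}
Call a sequence of tuples $A=(A_i)$ of Hermitian matrices \emph{admissible} if
$$\tr\dist(A_i,\ZZ)\to0\quad\textrm{for all }i,\qquad\Big\|\sum h_iA_i-1\Big\|_1\to0.$$

\begin{proposition}\label{prop-residue}
For a sequence of integers $N\to\infty$, let $\cV_N$ be $\mu_H$-stable bundles on $\cS_N$, of arbitrary ranks $r$. Suppose that $N\mu_H(\cV_N)\to\kappa$ and that $-N^2\ch_2(\cV_N)/r$ is bounded above. Then there is an admissible sequence with
$$\sum(\tr A_i)D_i-N\nu(\cV_N)\to0,\qquad q(A)\le-N^2\frac{\ch_2(\cV_N)}r+o(1).$$
\end{proposition}

\begin{proof}
Fix a small $\tau>0$. Constants $C$ are independent of $\tau$, $N$ and $r$, while constants $C_\tau$ may also depend on $\tau$. A quantity is \emph{small} if it is at most $C\tau+C_\tau/N$. For matrices this refers to $\|\cdot\|_1$. We prove the assertions up to small errors, and then let $\tau\to0$ slowly with $N$.

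\emph{Step 1: Test forms.} Fix a K\"ahler form $\omega$ on $S$ in the class $H$. For each $i$, fix a closed coordinate bidisc $|z|,|y|\le1$ which meets $D$ only in $D_i=\{z=0\}$. Take these bidiscs disjoint. Let $\eta_i$ be a nonnegative $2$-form in $y$ of integral $1$, supported in $|y|<1$. Extended by zero, it is a closed form on a thin neighborhood of $D$.

Let $\varphi$ run through a basis of the harmonic $2$-forms on $S$. Since $H^2(D)=\bigoplus H^2(D_i)$, near $D$ we can write $\varphi-\sum(\varphi\cdot D_i)\eta_i=d\zeta$. As $D$ has real codimension two, there are cutoff functions $\psi$, equal to $1$ near $D$, with $\|\psi\|_{L^2}+\|d\psi\|_{L^2}$ arbitrarily small. So we can choose $\varphi'=\varphi-d(\psi\zeta)$ with
$$\|\varphi-\varphi'\|_{L^2}\le\tau,\qquad\varphi'=\sum(\varphi\cdot D_i)\eta_i\ \textrm{ on a neighborhood $U$ of $D$}.$$
Shrink $U$ so that its volume is at most $\tau^2$.

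Choose $\lceil\tau^{-2}\rceil$ dyadic radii $\rho\le\tau$ such that the tubes $|z|\le2\rho$ in the bidiscs lie in $U$. The \emph{shell} of radius $\rho$ is the region $\rho\le|z|\le2\rho$ in the bidiscs. For each $\rho$, choose a smooth function $\chi:S\to[0,1]$ which vanishes near $D$ and equals $1$ outside $U$. We require that on the bidiscs it is a nondecreasing function of $|z|$ which rises from $0$ to $1$ across the shell, with derivative at most $C/\rho$. Let $\Omega\subset S\setminus D$ be a compact set containing all the shells and the supports of all the $\chi$. Lemma \ref{lem-frame}, applied to $S\setminus D$, gives $\Omega'$. All of these choices depend only on $\tau$.

\emph{Step 2: The connection.} Let $\omega_N$ be an orbifold K\"ahler form on $\cS_N$ in the class $H$. For example, add to $\omega$ a small multiple of $i\partial\bar\partial\sum|\sigma_i|^{2/N}$, where $\sigma_i$ defines $D_i$. Put $\omega_s=(1-s)\omega+s\omega_N$. Choose $0<s<\frac12$, depending on $N$ and $\tau$, so that $|\omega_s-\omega|\le\tau$ on $\Omega'$, the $\omega_s$-volume of $U$ is at most $2\tau^2$, and
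\begin{equation}\label{eq-tube}
\int_{|z|\le2\rho}\omega_s\wedge\eta_i\le C\tau^2\qquad\textrm{for all $i$ and all our radii $\rho$}.
\end{equation}

Give $\cV_N$ its Hermite-Einstein connection for $\omega_s$. Put $\Theta=\frac i{2\pi}F$ and $\mu=\mu_H(\cV_N)$. Then $\Theta\wedge\omega_s=\mu\,\omega_s^2$, and the Chern-Weil formula gives
\begin{equation}\label{eq-CW}
\|\Theta\|^2_{L^2(\omega_s)}=2\mu^2-2\frac{\ch_2(\cV_N)}r\le\frac C{N^2}.
\end{equation}
By the pigeonhole principle, $N\Theta$ has $L^2$ norm at most $C\tau$ on one of the shells. Fix this $\rho$ and the corresponding $\chi$.

Let $u$ be given by Lemma \ref{lem-frame}, so that $\nabla u$ and $\dist(u)$ have $L^2$ norm at most $C_\tau/N$ on $\Omega$. The matrix-valued $1$-form $a=\frac{iN}{2\pi}u^*\nabla u$ satisfies
\begin{equation}\label{eq-da}
da=Nu^*\Theta u+\frac{iN}{2\pi}\nabla u^*\wedge\nabla u,\qquad\int_\Omega\|N\nabla u^*\wedge\nabla u\|_1\le\frac{C_\tau}N.
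\end{equation}
Work in the $i$th bidisc. For $\rho\le t\le2\rho$, define the period
$$b(t,y)=-\oint_{|z|=t}a.$$
We average over $(t,y)$ using the probability measure $d\chi(t)\,\eta_i(y)$, and put $b_i=\avg b$.

\emph{Step 3: The periods are almost constant.} By Stokes' theorem, the derivatives of $b$ in $t$ and $y$ are bounded in $\|\cdot\|_1$ by $C$ times the integral of $\|da\|_1$ along the circle, with respect to arc length. The $L^1$ Poincar\'e inequality on $[\rho,2\rho]\times\{|y|\le1\}$ gives
$$\avg\|b-b_i\|_1\le\frac C\rho\int_{\rm shell}\|da\|_1.$$
The shell has volume at most $C\rho^2$. By \eqref{eq-da}, the Cauchy-Schwarz inequality and the choice of $\rho$, the right side is small.

\emph{Step 4: The periods are almost integral.} On each circle, choose a base point where $\dist(u)$ takes its minimum $d_0$. Let $u_0$ be the value of $u$ there, let $T$ be the inverse of the holonomy around the circle, and let $\ell=\oint|\nabla u|$. We have $\avg(\ell^2+d_0^2)\le C_\tau/N^2$. Writing $u$ in a parallel frame along the circle gives
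$$\Big\|\oint u^*\nabla u-u_0^*(T-1)u_0\Big\|_1\le\ell^2,\qquad\|T-1\|_2\le\ell+2d_0.$$
Use a unitary frame nearest to $u_0$ to regard $T$ as a matrix. It follows that
\begin{equation}\label{eq-hol}
\avg\Big\|b-\frac N{2\pi i}(T-1)\Big\|_1+N\avg\|T-1\|_2^2\le\frac{C_\tau}N.
\end{equation}

In the orbifold chart $z=\tilde z^N$, the circle lifts to the arc of a sector of angle $2\pi/N$. A generator of the local group interchanges the two radii of the sector. Hence there is a unitary $T_0$ with $T_0^N=1$ such that $TT_0^{-1}$ is conjugate to the holonomy around the sector or to its inverse. The holonomy around a disc differs from $1$ by at most the integral of the curvature, in any unitarily invariant norm. Therefore
$$\avg\|T-T_0\|_2\le C\int_{|z|\le2\rho}|\Theta|_{\omega_s}\,\omega_s\wedge\eta_i\le\frac{C\tau}N.$$
The last inequality uses Cauchy-Schwarz, \eqref{eq-tube}, \eqref{eq-CW} and $\eta_i\le C\omega_s$. Since $\|T-T_0\|_2\le2$, it follows from \eqref{eq-hol} that $N\avg\|T_0-1\|_2^2$ is small.

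Write $T_0=\exp(2\pi iQ/N)$, where $Q$ is Hermitian with integer eigenvalues in $[-N/2,N/2]$. Then
$$\Big\|\frac N{2\pi i}(T_0-1)-Q\Big\|_1\le CN\|T_0-1\|_2^2.$$
So $\avg\|b-Q\|_1$ is small. Combining this with Step 3, we find a circle for which $b_i-Q$ is small.

\emph{Step 5: The matrices $A_i$.} Let $f=\chi Nu^*\Theta u$. This is a $2$-form on $S$ with values in Hermitian matrices, and $\|f\|_{L^2}\le C$. Let $\xi$ be its $\omega$-harmonic part. By Step 1 and \eqref{eq-da}, the matrix $\xi\cdot\varphi=\int f\wedge\varphi$ differs by a small amount from
$$\int\chi\,da\wedge\varphi'=-\int d\chi\wedge a\wedge\varphi'=\sum(\varphi\cdot D_i)b_i.$$
Thus $\xi-\sum b_iD_i$ is small. Define Hermitian matrices $A_i$ by letting $\sum A_iD_i$ be the orthogonal projection of $\xi$ onto the span of the classes $D_i$, for the $L^2$ inner product on harmonic forms. Then $A_i-b_i$ and $\xi-\sum A_iD_i$ are small. By Step 4, $\tr\dist(A_i,\ZZ)$ is small.

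The matrix $\xi\cdot H=\int f\wedge\omega$ differs by a small amount from $\int f\wedge\omega_s=N\mu\int\chi u^*u\,\omega_s^2$, and hence from the scalar $N\mu$. So
\begin{equation}\label{eq-balance}
\kappa\sum h_iA_i-N\mu\quad\textrm{is small}.
\end{equation}
Similarly,
$$(N\nu(\cV_N)-\tr\xi)\cdot\varphi=\int N\tr\big(\Theta(1-\chi uu^*)\big)\wedge\varphi$$
is small by Cauchy-Schwarz for the metric $\omega_s$. Therefore $\sum(\tr A_i)D_i-N\nu(\cV_N)$ is small.

Finally, orthogonal projection does not increase the $L^2$ norm, and this norm is $|\cdot|_H$ on divisor classes. By \eqref{eq-CW},
$$2q(A)+2\Big\|\kappa\sum h_iA_i\Big\|_2^2\le\|f\|_{L^2}^2\le2N^2\mu^2-2N^2\frac{\ch_2(\cV_N)}r+C\tau.$$
By \eqref{eq-balance}, the second term on the left is at least $2N^2\mu^2$, up to a small error. This proves the bound on $q(A)$.
\end{proof}

\subsection{The lower bound}

\begin{lemma}\label{lem-round}
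If there is an admissible sequence with $\tr A_i\to\alpha_i$ and $\limsup q(A)\le q_0$, then $\bI$ has an approximate realization.
\end{lemma}

\begin{proof}
Let $\bar A_i=\max(0,\min(A_i,1))$ and $Z_i=A_i-\bar A_i$, and put $z_i=\tr(Z_i^2+|Z_i|)$. Admissibility gives $\tr\bar A_i(1-\bar A_i)\to0$, so $\tr(A_i^2-A_i)=z_i+o(1)$. We also have
$$\tr A_i(1-A_j)\ge\tr\bar A_i(1-\bar A_j)-z_i-z_j.$$
Each index lies in at most $n$ incident pairs. Therefore
\begin{align*}
q(A)-q_0&=(n+1)\sum_i\tr(A_i^2-A_i)+\sum_{i\prec j}\tr A_i(1-A_j)+o(1)\\
&\ge\sum_iz_i+\sum_{i\prec j}\tr\bar A_i(1-\bar A_j)+o(1).
\end{align*}
The terms of the last two sums are nonnegative, so they tend to zero. Rounding the eigenvalues of $\bar A_i$ to $0$ or $1$ gives the required projections.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-root} (2)]
Let $\cC\subset\RR^I\times\RR$ be the set of $(y,t)$ for which there is an admissible sequence with $\tr A_i\to y_i$ and $\limsup q(A)\le t$. It is closed by a diagonal argument, and it is convex because we can take direct sums. It is thus the epigraph of a lower semicontinuous convex function $g$, possibly infinite, with $g(y)\ge\sum y_i^2$. By Lemma \ref{lem-round}, $g(\alpha)>q_0$.

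Choose an affine function below $g$ whose value at $\alpha$ exceeds $q_0$. Its linear part has the form $-\beta\cdot\sum y_iD_i$, with $\beta$ in the span of the $D_i$. So for some $\epsilon>0$,
\begin{equation}\label{eq-sep}
t+\beta\cdot\sum y_iD_i\ge q_0+\beta\cdot\nu_0+\epsilon\qquad\textrm{on }\cC.
\end{equation}
Since $t\ge\sum y_i^2$ on $\cC$, we may decrease $\epsilon$ and take $\beta$ rational. On $\cC$ we have $H\cdot\sum y_iD_i=\kappa=H\cdot\nu_0$. So adding a multiple of $H$ to $\beta$ preserves \eqref{eq-sep}, and we may assume $\beta\cdot H=\nu_0\cdot H$.

Suppose the assertion fails for infinitely many $N$. Then there are $\mu_H$-stable bundles $\cV_N$ with $Nx(\cV_N)\to0$ and
$$N^2E(\cV_N)\le\Delta_0-\tfrac12(\nu_0-\beta)^2+o(1).$$
By the Bogomolov inequality and the Hodge index theorem, $N\nu(\cV_N)$ is bounded. Expanding $E$, the last inequality becomes
$$-N^2\frac{\ch_2(\cV_N)}r+\beta\cdot N\nu(\cV_N)\le q_0+\beta\cdot\nu_0+o(1).$$
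After passing to a subsequence, Proposition \ref{prop-residue} gives a point of $\cC$ which violates \eqref{eq-sep}.
\end{proof}

\section{Bogomolov inequalities on cyclic covers}\label{sec-cover}

In this section, we transport both parts of Theorem \ref{thm-root} to surfaces of general type.

Let $(\cS,H,B)$ be as in \S\ref{ssec-LP}. Let $L$ be a line bundle with ample class, and let $\pi:\cX\to\cS$ be the cyclic cover of degree $d$ branched along a smooth divisor in $|dL|$. Thus $\pi_*\OO_\cX=\bigoplus_{i=0}^{d-1}L^{-i}$. We denote pulled back classes by the same letters. Throughout this section, we divide intersection numbers and $\ch_2$ on a cover by its degree, so that pullback preserves them.

\subsection{Pullback and pushforward}

\begin{lemma}\label{lem-pullback}
If $\cV$ is a $\mu_H$-stable bundle on $\cS$, then $\pi^*\cV$ is $\mu_H$-stable.
\end{lemma}

\begin{proof}
The maximal destabilizing subsheaf and the socle are Galois invariant and descend, so $\pi^*\cV$ is polystable (see \cite[\S3.2]{HL}). It is simple, because $\Hom(\pi^*\cV,\pi^*\cV)=\bigoplus_i\Hom(\cV,\cV\otimes L^{-i})=\CC$.
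\end{proof}

\begin{theorem}\label{thm-cover}
Let $\cX_k\to\cS$ be cyclic covers as above, defined by line bundles $L_k$. Suppose that $\ell_k=\sqrt{L_k^2}\to\infty$ and $H_k=L_k/\ell_k\to H$. Then
$$\liminf_k\lambda(\cX_k,H,B)\ge\lambda(\cS,H,B).$$
\end{theorem}

\begin{proof}
Suppose the left side is $\gamma<\infty$. After passing to a subsequence, there is a $\gamma$-sequence for $(\cX_k,H,B)$. By Lemma \ref{lem-select} (2), there is one for $(\cX_k,H_k,B)$, and we may assume that it consists of bundles. By the same lemma, it suffices to produce one for $(\cS,H_k,B)$. Drop the index $k$, let $\cV$ be the bundle on $\cX$, and compute slopes with respect to $L/\ell$.

The fiber product $\cX\times_\cS\cX$ is the union of the graphs of the deck transformations $g^i$. In the total space of $\pi^*L$ it has equation $\prod_i(z'-\zeta^iz)=0$, where $\zeta$ is a primitive $d$th root of unity. Filter its structure sheaf by the partial products. This gives a filtration of $\pi^*\pi_*\cV$ with factors
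$$(g^i)^*\cV\otimes L^{-i},\qquad 0\le i<d.$$
These are semistable of the same rank, and they have $x=x(\cV)-i\ell$ and $E=E(\cV)$.

Let $\cW_j$ be the Harder-Narasimhan factors of $\pi_*\cV$, and write $x(\cW_j)=x(\cV)-t_j\ell$. The filtration bounds the degree of every subsheaf of $\pi_*\cV$. Explicitly, the Harder-Narasimhan polygon of $\pi_*\cV$ lies below that of $\bigoplus(g^i)^*\cV\otimes L^{-i}$ and has the same endpoints. By the Hardy-Littlewood-P\'olya inequality, $\avg\psi(t_j)\le\avg\psi(i)$ for every convex function $\psi$. Take $\psi$ to be the piecewise linear function that agrees with $t^2$ at the integers. Since $\psi(t)\ge t^2+\frac12\dist(t,\ZZ)$, we get
$$\avg i^2-\avg t_j^2\ge\tfrac12\avg\dist(t_j,\ZZ).$$

The two filtrations have the same total $\ch_2^B$, and $\avg t_j=\avg i$. By the definition of $E$,
$$\avg E(\cW_j)=E(\cV)-\frac{\ell^2}2\left(\avg i^2-\avg t_j^2\right)\le E(\cV)-\frac{\ell^2}4\avg\dist(t_j,\ZZ).$$
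The left side is nonnegative. Let $n_j$ be an integer nearest to $t_j$. The semistable sheaves $\cW_j\otimes L^{n_j}$ then satisfy
$$\avg E\le E(\cV),\qquad\avg|x|\le|x(\cV)|+\frac{4E(\cV)}\ell\to0.$$
Lemma \ref{lem-select} (1) completes the proof.
\end{proof}

\subsection{Removing the stabilizers}\label{ssec-tower}
We apply a version of Kawamata's covering trick \cite{Kawamata} to $\cS_N$, for $N\ge2$. Let $H_0$ be an integral ample divisor on $S$ proportional to $H$. Write $D=D'+D''$ and $\sum R_i=R'+R''$, separating the points of $\bI$ from its lines. A \emph{tower} over $\cS_N$ is obtained as follows, with all curves defined over $\QQ$.
\begin{enumerate}
\item Choose smooth ample curves
$$C_1\in|Nk_1H_0+D'|,\qquad C_2\in|Nk_2H_0+D''|,\qquad C_3\in|Nk_3H_0+D|$$
on $S$ such that $D+C_1+C_2+C_3$ has simple normal crossings. Take successively the cyclic covers of degree $N$ branched along them, with $L=k_1H_0+R'$, $k_2H_0+R''$ and $k_3H_0+R'+R''$. Call the result $X_0$.
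\item Take one or more double covers $X_{l+1}\to X_l$, each branched along a smooth ample curve and defined by $L=kH_0-K_{X_l}$ for some $k>0$. Call the last one $X$.
\end{enumerate}
At each step, a suitable curve exists for every large $k$ by Bertini's theorem.

\begin{lemma}\label{lem-tower}
The stack $X_0$ is a smooth projective surface. The surface $X$ is simply connected, and $K_X$ is a positive multiple of $H$.
\end{lemma}

\begin{proof}
The covers are smooth because of the normal crossings condition. The stabilizer of a point of $X_0$ acts trivially on the fiber of the $j$th line bundle, unless the point lies over $C_j$. A node of $D$ lies on no $C_j$, and its stabilizer acts faithfully on the sum of the first two line bundles. A smooth point of $D$ lies on at most one $C_j$, and its stabilizer acts faithfully on two of the three line bundles. So $X_0$ has trivial stabilizers. It is finite over $S$, hence projective.

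We use the following case of a theorem of Nori \cite[Proposition 3.27]{Nori}. Let $C$ be a nodal curve on a smooth projective surface $Y$, whose components are smooth and have positive self-intersection, and let $D$ be a curve transverse to $C$. Then the kernel of $\pi_1(Y\setminus(C\cup D))\to\pi_1(Y\setminus D)$ is abelian.

Since $S\setminus D$ is simply connected, $\pi_1(S\setminus(D\cup C_1\cup C_2\cup C_3))$ is abelian and generated by the meridians of the three $C_j$. Over this open set, $X_0$ is a Galois cover with group $(\ZZ/N)^3$. Its fundamental group there is thus generated by the $N$th powers of the meridians. These are meridians of curves in $X_0$, so $X_0$ is simply connected. The same argument applies to each double cover. Finally, the canonical class of $X_{l+1}$ is the pullback of $K_{X_l}+L=kH_0$.
\end{proof}

\section{Uncomputability}\label{sec-proof}

We now combine the previous three sections. From here on, intersection numbers on surfaces have their usual meaning.

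\begin{theorem}\label{thm-reduction}
There is an algorithm which, given a Turing machine $M$, lists triples $(X_j,\nu_j,\Delta_j)$, where $X_j$ is a simply connected smooth projective surface over $\QQ$ with $K=K_{X_j}$ ample, with the following properties.
\begin{enumerate}
\item If $M$ halts, then every $X_j$ has a $\mu_K$-stable bundle of total slope $\nu_j$ and discriminant $\Delta_j$.
\item If $M$ does not halt, then for every $C$ there are an index $j$ and a rational class $B$ with $B\cdot K=\nu_j\cdot K$ and
$$\lambda(X_j,K,B)>\Delta_j-\tfrac12(\nu_j-B)^2+C.$$
\end{enumerate}
\end{theorem}

\begin{proof}
For each structure $\bI_m$ of Theorem \ref{thm-config}, construct $S$ and $H$ as in \S\ref{sec-root}. List all towers $X\to\cS_N$, for all $m>m_0$ and $N\ge n$. This is effective. The conditions on the branch curves are decidable, and $X$ is the normalization of $S$ in an explicit radical extension of its function field. If $X\to S$ has degree $d$, output
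$$\left(X,\ \frac{\nu_0}N,\ \frac{d\Delta_0}{N^2}\right).$$
By Lemma \ref{lem-tower}, $X$ is a surface of the required kind, and $\mu_K$-stability is $\mu_H$-stability.

If $M$ halts, then (1) follows from Theorem \ref{thm-config}, Theorem \ref{thm-root} (1) and Lemma \ref{lem-pullback}.

Suppose $M$ does not halt. Choose $m$ so that $\bI_m$ has no approximate realization. By Theorem \ref{thm-root} (2), there are $\beta$, $N\ge n$ and $\epsilon>0$ such that, for $B=\beta/N$,
$$\lambda(\cS_N,H,B)>\frac{\Delta_0-\frac12(\nu_0-\beta)^2}{N^2}+\epsilon.$$
Build a tower by taking $k$ sufficiently large at each step. By Theorem \ref{thm-cover}, each step preserves this strict inequality for the normalized intersection form. Returning to the usual form on $X$ multiplies both sides by $d$. With enough double covers we have $d\epsilon>C$, and (2) follows.
\end{proof}

Note that the algorithm does not need to know how large $m$, $N$ and the $k$ must be, since it lists all choices.

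\begin{proof}[Proof of Theorem \ref{thm-gap}]
In case (2) of Theorem \ref{thm-reduction}, a $\mu_K$-semistable sheaf $\cV$ of total slope $\nu_j$ has $x(\cV)=0$. Hence $\Delta(\cV)-\frac12(\nu_j-B)^2=E(\cV)\ge\lambda(X_j,K,B)$, and $\Delta(\cV)>\Delta_j+C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-list} and Theorem \ref{thm-main}]
Suppose that for every $(X,\nu)$ the set $\mathcal B$ contains a triple with $c>\delta_{K_X}(\nu)-C$. By Theorem \ref{thm-gap}, $M$ fails to halt if and only if $\mathcal B$ contains a triple $(X_j,\nu_j,c)$ with $c>\Delta_j$ for some $j$. The machines that do not halt would then be recursively enumerable, which is false. This proves Corollary \ref{cor-list}.

If an algorithm returned a number $f(X,\nu)$ within $C$ of $\delta_{K_X}(\nu)$, then the triples $(X,\nu,f(X,\nu)-C)$ would contradict the corollary for the constant $3C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-Bridgeland}]
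For each $j$ and each rational $B$ with $B\cdot K=\nu_j\cdot K$, put $a=\frac12(\nu_j-B)^2-\Delta_j$. If $M$ halts, then the stable bundle of Theorem \ref{thm-reduction} (1) shows that $a\le-\lambda(X_j,K,B)$ for all $j$ and $B$. If $M$ does not halt, then $a>-\lambda(X_j,K,B)$ for some $j$ and $B$. By Dell's theorem, an enumeration of the geometric central charges would again enumerate the machines that do not halt.
\end{proof}

\end{document}
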